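\documentclass{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=17cm,textheight=21cm,heightrounded]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\nabla}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Partial regularity in the two-phase Stefan problem]{Size and rectifiability of the singular set in the two-phase Stefan problem}
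\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
We prove a partial regularity theorem for weak solutions to the two-phase Stefan problem in $\R^n$, with no flatness, monotonicity or non-degeneracy assumption. The points of space where the free boundary is ever singular form a rectifiable set of locally finite $(n-1)$-dimensional measure, and almost every one of them is singular only finitely many times. As a consequence, at all but countably many times the free boundary is a $C^\infty$ hypersurface of locally finite area outside a closed set of zero area. Colliding planar fronts show that the dimension $n-1$ is optimal and that exceptional times occur. The proof rests on a new interaction estimate, which bounds the De Giorgi excess of the interface by the perimeter dissipated in the future.
\end{abstract}

\maketitle

\section{Introduction}

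In this paper we determine the size and the structure of the set where the free boundary of the two-phase Stefan problem fails to be smooth. We consider weak solutions to
\begin{equation}\label{eq:1}
\begin{cases}
\partial_t h-\Delta u=0\\
h=\chi+c_+u^+-c_-u^-,\qquad \mathbf 1_{\{u>0\}}\le\chi\le \mathbf 1_{\{u\ge0\}}
\end{cases}
\qquad\text{in }\Omega\times(0,T).
\end{equation}
Here $n\ge2$, $\Omega\subset\R^n$ is open, $T<\infty$, $c_\pm>0$ and $u^\pm=\max\{\pm u,0\}$. The function $u$ is the temperature, $h$ is the enthalpy and $\chi$ is the liquid fraction, while $\D$ and $\Delta$ act on $x=(x',x_n)$. Weak solutions are specified in Definition \ref{def:sol}.

The \emph{free boundary} is $\Gamma=\{u=0\}$. A point of $\Gamma\cap\{0<t<T\}$ is \emph{regular} if near it, after a rotation in $x$, the function $u$ has the sign of $x_n-f(x',t)$ for some $f\in C^\infty$. Then $u^\pm$ are smooth up to $\Gamma$, with non-zero gradients, and the liquid advances with normal velocity $|\D u^+|-|\D u^-|$. The remaining points form the relatively closed \emph{singular set} $\Sigma$. We write $\Gamma_t$, $\Sigma_t$ for the time slices, and $S$ for the closure in $\Omega$ of $\bigcup_t\Sigma_t$.

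\smallskip

Our starting point is the work of Audrito, Fioravanti and Vita \cite{AudFioVit25} on Schauder estimates for parabolic equations with degenerate or singular weights, whose intended application is the smoothness of parabolic free boundaries. Such estimates, like the hodograph method of \cite{KinNir77}, apply once the free boundary is known to be a $C^{1,\alpha}$ graph. The question behind them is how much of the free boundary of a weak solution has this property. We answer it for the model problem \eqref{eq:1}. In hodograph variables this is again an equation with a singular weight, now containing a Dirac mass on the characteristic hyperplane, see \eqref{eq:hodo}.

In the \emph{one-phase} case $u\ge0$, an integration in time reduces \eqref{eq:1} to the parabolic obstacle problem. Caffarelli \cite{Caf77} proved regularity outside a singular set, and Figalli, Ros-Oton and Serra \cite{FigRosSer24} showed that this set has parabolic dimension at most $n-1$.

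With \emph{two phases} this reduction is lost. The interface may move back and forth, and the temperature may vanish on it to any order. Weak solutions exist and are unique, see \cite{Fri68}, and $u$ is continuous \cite{CafEva83,DiB82}. The regularity theorems for the free boundary in the literature are conditional. Athanasopoulos, Caffarelli and Salsa \cite{AthCafSal96,AthCafSal98} treated free boundaries that are Lipschitz and non-degenerate, or suitably flat. Koch \cite{Koc98} proved that classical solutions are smooth, and Choi and Kim \cite{ChoKim12} studied the regularization of Lipschitz initial data. The perturbative method of De Silva, Forcillo and Savin \cite{DeSForSav21} is being extended to non-degenerate two-phase solutions, see \cite{FerGioJes26}. More recently, Kriventsov and Weiss \cite{KriWei26} classified the radial singularities, and Paiano and Velichkov \cite{PaiVel26} estimated the displacement of the free boundary of weak solutions.

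\subsection*{Main results}
Our main theorem is the following.

\begin{teo}\label{teo1}
Let $u$ be a weak solution to \eqref{eq:1}. Assume that $h(\cdot,0)\in BV_\loc(\Omega)$ and that $\Gamma_0$ is a (possibly empty) locally Lipschitz hypersurface across which $u(\cdot,0)$ changes sign. Then, for every compact set $K\subset\Omega$:
\begin{itemize}
\item[(a)] $S$ is countably $\HH^{n-1}$-rectifiable and $\HH^{n-1}(S\cap K)<\infty$;
\item[(b)] $\sup_{0<t<T}\HH^{n-1}(\Gamma_t\cap K)<\infty$;
\item[(c)] the number of singular times is integrable:
\begin{equation}\label{eq:main}
\int_K\#\{t:(x,t)\in\Sigma\}\,d\HH^{n-1}(x)<\infty .
\end{equation}
\end{itemize}
In particular $\HH^n(\Sigma)=0$ and $\sum_t\HH^{n-1}(\Sigma_t\cap K)<\infty$. Thus, for all but countably many $t$, the set $\Gamma_t$ is a $C^\infty$ hypersurface outside a closed set of zero $\HH^{n-1}$ measure.
\end{teo}

Away from the initial interface no assumption on the data is needed.

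\begin{cor}\label{cor1}
For every weak solution to \eqref{eq:1}, the conclusions of Theorem \ref{teo1} hold in $\Omega\setminus\Gamma_0$. Moreover, for each compact $K\subset\Omega\setminus\Gamma_0$ and $r\in(0,1)$, the $r$-neighborhood of $S\cap K$ has volume at most $Cr$, with $C$ independent of $r$.
\end{cor}

When a planar slab of ice melts completely, $\Sigma_t$ is a hyperplane at the instant of collapse. So the dimension $n-1$ in (a) and (c) cannot be lowered, and exceptional times cannot be avoided. We do not prove the space-time bound $\dim\Sigma\le n-1$ that holds for one phase.

\smallskip

Three features of \eqref{eq:1} shape the proof.
\begin{itemize}
\item We have no monotonicity formula giving homogeneous blow-ups. We use instead the defect in the $L^1$ contraction between $u$ and its translates. For $J=[t_1,t_2]$ this is the nonnegative measure on $\Omega$
\begin{equation}\label{eq:m}
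m(J):=\Delta G_J+|\D h(t_1)|-|\D h(t_2)|,\qquad G_J:=\int_J|\D u|\,dt,
\end{equation}
which we call the \emph{dissipation}. It is locally finite and scales like an area.
\item Since $u$ may be arbitrarily small, there is no natural time scale. We measure time with the \emph{clocks}
\[
\TT(J,B):=\int_J\int_B|u|,\qquad \GG(J,B):=\int_J\int_B|\D u| .
\]
\item There are no density estimates. Droplets and filaments of negligible volume have to be removed by the evolution itself.
\end{itemize}

The link between dissipation and geometry is De Giorgi's \emph{excess}
\[
\EE(t,B):=|\D h(t)|(B)-|\D h(t)(B)|,
\]
which increases with $B$ and vanishes on a single planar front. Our key estimate says that excess cannot be carried out of a ball, however long one waits: it either stays nearby or is dissipated.

\begin{teo}\label{teo:excess}
Let $u$ be a weak solution in $B_{4n}\times J$, $J=[t_0,t_1]$, with $h(t_0)\in BV_\loc$ and $\osc h(t_0)\le2$. Then
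\[
\EE(t_0,B_1)\le C(n)\big(D+\sqrt D\big),\qquad D:=m(J)(B_{4n})+\EE(t_1,B_{4n}).
\]
\end{teo}

From it we derive an $\e$-regularity theorem. Flatness is defined in Definition \ref{def:flat}, and $R:=400n^2$ throughout.

\begin{teo}\label{teo:eps}
Given $\Lambda\ge1$ and $\delta>0$ there is $\e>0$, depending only on $n,c_\pm,\Lambda,\delta$, with the following property. Let $u$ be a weak solution in $B_R\times[t_-,t_+]$, $t_-<0<t_+$, with $\chi\in\{0,1\}$, $h(t_-)\in BV_\loc$ and
\begin{equation}\label{eq:osc}
\osc_{B_R\times J}u\le\e\quad\text{whenever }|J|\le1.
\end{equation}
Assume that $m([t_-,t_+])(B_R)\le\e$, that $\TT([t_-,0],B_1)\ge1/\e$, and that either
\[
\mathrm{(A)}\ \ \EE(t_+,B_R)\le\e,\qquad\text{or}\qquad \mathrm{(B)}\ \ \EE(t_+,B_R)\le\Lambda\ \text{ and }\ \GG([0,t_+],B_1)\ge1/\e .
\]
Then all zeros of $u$ in $B_1\times\{0\}$ are regular and $\delta$-flat at scale $1$, and the spatial unit normals to $\Gamma$ at any two of them, pointing into $\{u>0\}$, differ by at most $\delta$.
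\end{teo}

The argument runs as follows.
\begin{itemize}
\item[(i)] The positive and negative parts of $\partial_eh$ diffuse on disjoint sets, so their Coulomb interaction can decrease only through dissipation. This gives Theorem \ref{teo:excess} (Section \ref{sec:int}). The interaction plays a role similar to Glimm's functional \cite{Gli65}.
\item[(ii)] Free boundaries that stay flat while the clock runs are smooth (Section \ref{sec:flat}). As in \cite{DeSForSav21}, we linearize around moving planes. We use flatness at all larger scales as in \cite{CafRoqSav10}, and the compactness step adapts an idea of Silvestre \cite{Sil11}.
\item[(iii)] A clearing lemma turns closeness in measure to a half-space into flatness, which gives Theorem \ref{teo:eps} (Section \ref{sec:eps}).
\item[(iv)] The dissipation then has positive $(n-1)$-density on $S\setminus\Gamma_0$. We prove rectifiability by blowing up this measure, in the spirit of \cite{DeLOttWes03}, and by a projection argument of Marstrand--Mattila type \cite[Chapter 16]{Mat95}. Rectifiability in turn prevents the clock from stopping, and \eqref{eq:main} follows (Section \ref{sec:sing}).
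\end{itemize}

\section{Preliminaries}

We collect here the definitions and some tools. We write $Q_\rho(x,t)=B_\rho(x)\times(t-\rho^2,t]$. Unless otherwise stated, constants depend only on $n$ and $c_\pm$. The word \emph{caloric} refers to $c_+\partial_t-\Delta$ or to $c_-\partial_t-\Delta$, according to the phase. We use freely the Harnack, Hopf and Carleson inequalities and the boundary Schauder estimates for these operators \cite{Lie96,CafSal05}, as well as standard facts on $BV$ functions, densities and rectifiable sets \cite{AmbFusPal00,Mat95}.

\subsection{Weak solutions}

\begin{defi}\label{def:sol}
A weak solution in $\Omega\times[t_-,t_+]$ is a pair $(u,\chi)$ satisfying \eqref{eq:1} in distributions, with $u\in C(\Omega\times[t_-,t_+])$, $\D u\in L^2_\loc(\Omega\times[t_-,t_+])$ and $\chi\in C([t_-,t_+];L^1_\loc(\Omega))$.
\end{defi}

This class contains the solutions of the usual initial-boundary value problems with bounded data and continuous initial temperature. It is invariant under $u\mapsto u(x_0+rx,t_0+r^2t)$, which is the only rescaling we use. Under it, $m$ and $\EE$ are multiplied by $r^{1-n}$, $\GG$ by $r^{-n-1}$ and $\TT$ by $r^{-n-2}$. The symmetry $(u,\chi)\mapsto(-u,1-\chi)$ exchanges the phases.

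Since $u$ is caloric in $\{u\ne0\}$, the functions $u^\pm$ are subcaloric, and
\begin{equation}\label{eq:mu}
\mu^\pm:=(\Delta-c_\pm\partial_t)u^\pm\ge0,\qquad\partial_t\chi=\mu^+-\mu^-,\qquad\partial_t(\chi+c_+u^+)=\Delta u^+-\mu^- .
\end{equation}
Integrating the local maximum principle in time, we also have
\begin{equation}\label{eq:sup}
\int_{t_1}^{t_2}\sup_{Q_\rho(x,t)}u^\pm\,dt\le C\rho^{-n}\int_{t_1-4\rho^2}^{t_2}\int_{B_{2\rho}(x)}u^\pm .
\end{equation}
We recall two classical facts, see \cite{Car99,Ott96}. The first is \emph{Kato's inequality}: any two weak solutions satisfy
\begin{equation}\label{eq:kato}
\partial_t|h_1-h_2|\le\Delta|u_1-u_2|\quad\text{in distributions.}
\end{equation}
The second is the \emph{comparison principle}: if $\partial_th_1\le\Delta u_1$ and $\partial_th_2=\Delta u_2$ in a cylinder, with $h_1\le h_2$ at the initial time and $u_1\le u_2$ on the lateral boundary, then $h_1\le h_2$.

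\begin{defi}\label{def:flat}
A zero $(x_0,t_0)$ of $u$ is $\delta$-flat at scale $\rho$, with unit normal $\nu$, if
\[
\pm u>0\quad\text{in }Q_\rho(x_0,t_0)\cap\{\pm(x-x_0)\cdot\nu>\delta\rho\}.
\]
\end{defi}

\subsection{The dissipation}\label{sec:diss}
Assume that $h(t_-)\in BV_\loc$. For $e\in\mathbb S^{n-1}$ and small $s>0$ set
\begin{equation}\label{eq:gv}
g=\frac{h(\cdot+se)-h}{s},\qquad v=\frac{u(\cdot+se)-u}{s},\qquad m_{e,s}=\Delta|v|-\partial_t|g|\ge0 .
\end{equation}
Since $\partial_tg=\Delta v$ and $u$ is a nondecreasing function of $h$,
\begin{equation}\label{eq:gpm}
\partial_tg^\pm=\Delta v^\pm-\tfrac12m_{e,s},\qquad v^\pm g^\mp=0 .
\end{equation}
Testing \eqref{eq:gv} with a cut-off function shows that $\sup_t|\D h(t)|(K)<\infty$ for compact $K$. As $s\to0$, we have $g^\pm(t)\rightharpoonup(\partial_eh(t))^\pm$ for every $t$, and $v\to\partial_eu$ in $L^1_\loc$. Hence, for $J=[t_1,t_2]$,
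\[
m_{e,s}(\cdot\times J)\rightharpoonup m_e(J):=\Delta\int_J|\partial_eu|\,dt+|\partial_eh(t_1)|-|\partial_eh(t_2)|\ge0 .
\]
The average of $m_e(J)$ over $e$ is a dimensional multiple of $m(J)$. Thus $m(J)\ge0$, and $m$ is additive on adjacent intervals.

We also need a matrix version. Let $F(p)=p\otimes p/|p|$, with $F(0)=0$, and
\begin{equation}\label{eq:bm}
\mathbf m(J):=\Delta\int_JF(\D u)\,dt+F(\D h(t_1))-F(\D h(t_2)).
\end{equation}
By symmetry, $\fint_{\mathbb S^{n-1}}|p\cdot e|\,e\otimes e\,de=\alpha_n|p|I+\beta_nF(p)$ with $\beta_n>0$. So $\mathbf m(J)$ is an average of the $m_e(J)$ with bounded matrix weights. It follows that $|\mathbf m(J)|\le Cm(J)$. Clearly $\operatorname{tr}\mathbf m(J)=m(J)$.

\begin{lem}\label{lem:bulk}
Let $\nu=\D u/|\D u|$ and $\mathfrak e(x)=\int_{t_-}^{t_+}|\D u||\D\nu|^2\mathbf 1_{\{u\ne0,\D u\ne0\}}dt$. Let $B\Subset\Omega$ be a ball.
\begin{itemize}
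\item[(a)] $\mathfrak e\,dx\le m([t_-,t_+])$ and, taking the curl of each row,
\[
\Big\|\curl\int_JF(\D u)\,dt\Big\|_{L^1(B)}^2\le C\,\GG(J,B)\int_B\mathfrak e .
\]
\item[(b)] If $J\subset(t_-,t_+)$ and $\Sigma\cap(B\times J)=\emptyset$, then $m(J)$ vanishes on every purely $(n-1)$-unrectifiable Borel subset of $B$ of zero Lebesgue measure.
\end{itemize}
\end{lem}

\begin{proof}
The space-time measure $\Delta|\D u|-\partial_t|\D h|$ is nonnegative, and it equals $|\D u||\D\nu|^2$ where $u\ne0$ and $\D u\ne0$. This gives the first claim. In $\{u\ne0\}$ the row $\nu_k\D u$ is locally Lipschitz. Its curl is $\D\nu_k\wedge\D u$ where $\D u\neq0$, and zero a.e.\ elsewhere. Multiplying by a cut-off $\eta(u)$ vanishing near $u=0$ creates no further term, because $\D\eta(u)\wedge\D u=0$. We let $\eta\to1$ and use H\"older's inequality to get (a).

For (b), we describe the space-time measure off $\Sigma$. Near a regular point $|\D u|$ is smooth on each side of $\Gamma$, so the measure is a bounded function plus a bounded multiple of $\HH^{n-1}|_{\Gamma_t}dt$. In $\{u\ne0\}$ and at fixed time, the measure $\Delta|\D u|$ is locally bounded below by a constant. It gives mass $O(r^{n-1})$ to balls of radius $r$, and mass $O(r^n)$ to those centered where $D^2u=0$ or $\D u\ne0$. So its singular part is absolutely continuous with respect to $\HH^{n-1}$ on the rectifiable set $\{\D u=0,\,D^2u\ne0\}$. Integrating in $t$ gives (b).
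\end{proof}

\subsection{Technical results}
It is known that mushy regions are not created, see \cite{GotZal91}. We include a proof of the local statement that we need.

\begin{lem}\label{lem:mush}
Let $u$ be a weak solution in $\Omega\times[0,T]$. For every $t_0$ we have $\chi(\cdot,t_0)\in\{0,1\}$ a.e.\ in $\Omega\setminus\Gamma_0$.
\end{lem}

\begin{proof}
For $s<t$, the function $W=\int_s^tu^+$ satisfies $\Delta W\ge[\chi+c_+u^+]_s^t$ by \eqref{eq:mu}. If $\Delta W$ is a measure, its absolutely continuous part vanishes a.e.\ on $\{W=0\}$ \cite[Theorem 1.1]{AmbPonRod20}. Fix a countable dense set $\mathcal Q\subset[0,t_0]$ containing $0$ and $t_0$. Then, for a.e.\ $x$ and all $s<t$ in $\mathcal Q$:
\begin{itemize}
\item if $u(x,\cdot)\le0$ on $[s,t]$, then $\chi(x,t)\le\chi(x,s)$;
\item if $u(x,\cdot)\ge0$ on $[s,t]$, then $\chi(x,t)\ge\chi(x,s)$.
\end{itemize}
As $\partial_t\chi$ is a finite measure on $K\times(0,T)$, the function $\chi(x,\cdot)$ has finite variation on $\mathcal Q$ for a.e.\ $x$. So $u(x,\cdot)$ changes sign finitely many times. If $u(x,0)\ne0$, there is therefore $s\in\mathcal Q$ such that $u(x,s)\ne0$ and $u(x,\cdot)$ does not change sign on $[s,t_0]$. Hence $\chi(x,t_0)=\chi(x,s)\in\{0,1\}$.
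\end{proof}

The next lemma removes small amounts of one phase.

\begin{lem}\label{lem:clear}
For every $\delta>0$ there is $\eta>0$ such that the following holds. Let $u$ be a weak solution in $B_2\times[t_1,t_2]$ with $|u|\le1$ and
\[
\sup_t\int_{B_2}\chi(t)+\int_{t_1}^{t_2}\int_{B_2}u^+\le\eta .
\]
If either $\int_{t_1}^{t_2}\int_{B_{1/2}}u^-\ge\delta$, or $u(\cdot,t_1)<0$ in $B_2$, then $u(\cdot,t_2)<0$ in $B_1$.
\end{lem}

\begin{proof}
Consider the first case. Let $d_k=c(k+1)^{-2}$, with $c$ so small that $\sum d_k\le\min\{\delta/2,1/4\}$. Define $\rho_k$ and $s_k$ by $\rho_0=2$, $s_0=t_1$,
\[
\rho_{k+1}=\rho_k-4d_k,\qquad\int_{s_k}^{s_{k+1}}\int_{B_{1/2}}u^-=d_k,\qquad\text{and set}\quad y_k=\sup_{[s_k,t_2]}\int_{B_{\rho_k}}\chi+\int_{s_k}^{t_2}\int_{B_{\rho_k}}u^+ .
\]
Fix $k$ and write $d=d_k$, $B=B_{\rho_k-d}$. By \eqref{eq:mu}, \eqref{eq:sup} and $|\{u(t)>0\}\cap B|\le y_k$,
\begin{equation}\label{eq:cl1}
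\mu^-(B\times(s_k,t_2))\le Cd^{-2}y_k,\qquad\int_{s_k+d^2}^{t_2}\int_Bu^+\le Cd^{-n}y_k^2 .
\end{equation}
Let $Z_t=\{u(t)\ge0\}\cap B_{\rho_k-2d}$, and let $P_\sigma$ be the Dirichlet semigroup of $c_-\partial_t-\Delta$ in $B$. Then $P_\sigma\mathbf 1_{Z_t}\le C\sigma^{-1/2}|Z_t|^{1/n}$. By a Harnack chain, $P_{d^2}\mathbf 1_{Z_t}\ge e^{-C/d^2}|Z_t|$ on $B_{1/2}$. We write Duhamel's formula for $u^-$ on $B\times(t-d^2,t)$, drop the nonnegative lateral term, and integrate over $Z_t$, where $u^-(t)=0$. This gives
\[
|Z_t|^{1-1/n}\int_{B_{1/2}}u^-(t-d^2)\le e^{C/d^2}\int_{B\times(t-d^2,t)}(t-s)^{-1/2}d\mu^-(x,s).
\]
Integrate over $t\in[s_k+d^2,s_{k+1}]$. The integral of $\int_{B_{1/2}}u^-(t-d^2)$ is at least $d-d^2\ge d/2$. So at some time in this interval $|Z_t|^{1-1/n}\le e^{C/d^2}y_k$. We integrate the last identity in \eqref{eq:mu} from that time on, against a cut-off function supported in $B_{\rho_k-2d}$. With \eqref{eq:cl1} we get, as long as $y_k\le1$,
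\[
y_{k+1}\le e^{C/d_k^2}\,y_k^{n/(n-1)} .
\]
Since $\sum_kd_k^{-2}(1-1/n)^k<\infty$, we have $y_k\to0$ if $\eta$ is small. So $\chi=0$ in $B_1\times[\lim s_k,t_2]$. There $u$ is caloric, nonpositive and not identically zero, and the strong maximum principle concludes.

In the second case take $s_k\equiv t_1$. Extended by zero to $t<t_1$, the function $u^+$ is subcaloric, so the second bound in \eqref{eq:cl1} holds with lower limit $t_1$. Integrating \eqref{eq:mu} from $t_1$ gives $y_{k+1}\le Cd_k^{-n-2}y_k^2$, and we conclude in the same way.
\end{proof}

Finally, we record the Stefan condition at a contact point.

\begin{lem}\label{lem:touch}
Let $d=x_n-\psi_1(x')-\psi_2(t)$ with $\psi_1\in C^2$ and $\psi_2\in C^1$, and let $u(P)=d(P)=0$. Assume that, in some $Q_\rho(P)$, we have $u>0$ where $d>0$, and $u\ge p_+d^+-p_-d^-$ with $p_\pm\in\R$. Then $\psi_2'\le(p_--p_+)|\D d|^2$ at $P$.
\end{lem}

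\begin{proof}
Let $P=0$. By Hopf's lemma we may increase $p_+$ so that $p_+>0$. Also $p_-\ge0$, since otherwise $u$ would be caloric near $P$ with a zero minimum there. Suppose that the conclusion fails. Choose $0<q_+<p_+$, $q_->p_-$ and $\sigma>0$ such that, for all small $\rho$, the function $\tilde d=d-\sigma(|x|^2-t)+\sigma\rho^2/2$ satisfies $\partial_t\tilde d<(q_+-q_-)|\D\tilde d|^2$ in $Q_\rho$.

Set $\Psi=\tilde d+L\tilde d^2$ and $\underline u=q_+\Psi^+-q_-\Psi^-$. For $L$ large and then $\rho$ small, $\underline u$ is subcaloric in each phase, and hence it is a subsolution of \eqref{eq:1}. On the parabolic boundary of $Q_\rho$ we have $\tilde d<d$, so $\underline u<u$. Comparison gives $u(P)\ge\underline u(P)>0$, a contradiction.
\end{proof}

\section{The interaction estimate}\label{sec:int}

In this section we prove Theorem \ref{teo:excess} and a variant of it for long clocks. Fix $g,v$ as in \eqref{eq:gv}, an interval $J=[t_0,t_1]$ and a ball $B=B_\varrho$ with $2n\le\varrho\le3n$. Let $\KK$ be the Green operator of $-\Delta$ in $B$, and set
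\[
\langle p,q\rangle=\int_Bp\,\KK q,\qquad \bar m=m_{e,s}(\overline B\times J),\qquad V^\pm=\int_Jv^\pm dt .
\]

\begin{lem}\label{lem:int}
\emph{(a)} Let $p_j^\pm\ge0$ be finitely many functions with compact support in $B$, such that $\sum_jp_j^\pm\le g^\pm(t_0)$ and $\KK p_j^\pm\le\lambda_j$. Then
\[
\sum_j\frac{\langle p_j^+,p_j^-\rangle}{\lambda_j}\le\bar m+\min_\pm\int_Bg^\pm(t_1).
\]
\emph{(b)} Let $p^\pm$ be one such pair, with $\KK p^\pm\le C\dist(\cdot,\partial B)$. Then, for every $N\ge1$,
\[
\big(\langle p^+,p^-\rangle-C\bar m\big)\int_{\partial B}\min\{V^++V^-,N\}\le C\int_B|g(t_1)|+CN\bar m .
\]
\end{lem}

\begin{proof}
\emph{Step 1. Discretization.} Take a partition $t_0=\tau_0<\dots<\tau_I=t_1$. Let $g_i^\pm=g^\pm(\tau_i)$, $V_i^\pm=\int_{\tau_{i-1}}^{\tau_i}v^\pm$ and $m_i=\frac12m_{e,s}(\cdot\times(\tau_{i-1},\tau_i))$. By \eqref{eq:gpm},
\begin{equation}\label{eq:disc}
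g_i^\pm+m_i=g_{i-1}^\pm+\Delta V_i^\pm,\qquad\sum_i\int_BV_i^\pm\,(g_{i-1}^\mp+g_i^\mp)=o(1)
\end{equation}
as the mesh tends to zero. The second relation holds because $v$ is uniformly continuous, $g$ is bounded and $v^\pm g^\mp=0$. For a fixed partition, we mollify in $x$ all these objects and the $p_j^\pm$, and we add a small positive constant to each $V_i^\pm$. Up to further errors $o(1)$, we may thus assume that everything is smooth and that $V_i^\pm>0$.

\smallskip

\emph{Step 2. Transport of a part of $g^\pm$.} We drop the sign. Fix a continuous $\vartheta:\partial B\to[0,1]$. Given $0\le p_{i-1}\le g_{i-1}$, solve
\[
-\Delta w_i+\frac{g_i+m_i}{V_i}\,w_i=p_{i-1}\quad\text{in }B,\qquad w_i=\vartheta V_i\quad\text{on }\partial B .
\]
By \eqref{eq:disc}, $V_i$ solves the same equation with right-hand side $g_{i-1}$. So $\theta_i=w_i/V_i$ takes values in $[0,1]$. Set $p_i=\theta_ig_i$ and $n_i=\theta_im_i$. Then $p_i+n_i=p_{i-1}+\Delta w_i$, that is,
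\begin{equation}\label{eq:pot}
\KK p_i=\KK p_{i-1}-w_i-\KK n_i+H_i,
\end{equation}
where $H_i$ is the harmonic extension of $\vartheta V_i$. We apply this to a pair $p^\pm$, always with $\vartheta=0$ for the minus sign. Then
\begin{equation}\label{eq:step}
\langle p_i^+,p_i^-\rangle-\langle p_{i-1}^+,p_{i-1}^-\rangle=\int_Bp_i^-H_i-\int_B\big(n_i^+\KK p_i^-+n_i^-\KK p_{i-1}^+\big)-\int_B\big(p_i^-w_i^++p_{i-1}^+w_i^-\big).
\end{equation}
By \eqref{eq:disc}, the sum over $i$ of the last integral is $o(1)$.

\smallskip

\emph{Step 3. Conclusion.} Take $\vartheta=0$ for both signs. By \eqref{eq:pot} the potentials decrease with $i$. So a pair with $\KK p^\pm\le\lambda$ satisfies, for every $l$,
\begin{equation}\label{eq:pers}
\langle p^+,p^-\rangle\le\langle p_l^+,p_l^-\rangle+\lambda\sum_i\int_B(n_i^++n_i^-)+o(1),\qquad\langle p_l^+,p_l^-\rangle\le\lambda\int_Bp_l^\pm .
\end{equation}
The scheme is linear, so the ratios $\theta_i$ of the different $p_j^+$ have sum at most $1$, and likewise for the $p_j^-$. Dividing by $\lambda_j$ and summing over $j$, with $l=I$, gives (a).

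For (b), the first inequality in \eqref{eq:pers} and $\KK p_l^+\le C\dist(\cdot,\partial B)$ give
\[
C\int_Bp_l^-\dist(\cdot,\partial B)\ge\langle p^+,p^-\rangle-C\bar m-o(1)\quad\text{for all }l .
\]
Now keep the $p_i^-$, and recompute the $p_i^+$ with $\vartheta=\min\{1,N/\sum_iV_i^+\}$. By \eqref{eq:pot}, $\KK p_i^+\le C+N$. By the Poisson formula, $H_i\ge c\dist(\cdot,\partial B)\int_{\partial B}\vartheta V_i^+$. We sum \eqref{eq:step} and use $\langle p_I^+,p_I^-\rangle\le C\int_B|g(t_1)|+o(1)$. This gives (b) with $V^+$ in place of $V^++V^-$. The same holds for $V^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:excess}]
Fix $e$, and let $Q_0\supset B_1$ be a cube of side $2$ with an edge parallel to $e$. Here $g$ stands for $g(t_0)$. It is the derivative in the direction $e$ of $h_s=\fint_0^sh(\cdot+\sigma e,t_0)\,d\sigma$. Hence every dyadic subcube $Q$ of $Q_0$, of side $\ell_Q$, satisfies
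\begin{equation}\label{eq:neutral}
\Big|\int_Qg\Big|\le2\ell_Q^{n-1}.
\end{equation}
We examine the dyadic cubes from small to large. Let $Q^*$ be $Q$ minus the previously selected cubes, and \emph{select} $Q$ if $\int_{Q^*}|g|>8\ell_Q^{n-1}$. Since $g$ is bounded, very small cubes are never selected. For $Q$ selected or $Q=Q_0$, let $p_Q^\pm=g^\pm\mathbf 1_{Q^*}$ and $a_Q^\pm=\int p_Q^\pm$. These sets $Q^*$ are disjoint.

By construction, $p_Q^\pm$ has mass at most $8\ell_{Q'}^{n-1}$ on each proper dyadic subcube $Q'$ of $Q$. So it has mass at most $C\min\{\rho,\ell_Q\}^{n-1}$ on balls of radius $\rho$. Let $k(\ell)=\ell^{2-n}$ if $n\ge3$, and $k(\ell)=\log(20/\ell)$ if $n=2$. Then
\[
\KK p_Q^\pm\le C\ell_Q^{n-1}k(\ell_Q),\qquad\langle p_Q^+,p_Q^-\rangle\ge c\,k(\ell_Q)\,a_Q^+a_Q^- .
\]
Lemma \ref{lem:int}(a) yields
\begin{equation}\label{eq:sumQ}
\sum_Q\ell_Q^{1-n}a_Q^+a_Q^-\le CD',\qquad D':=\bar m+\min_\pm\int_Bg^\pm(t_1).
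\end{equation}
Let $\sum'$ denote the sum over selected cubes. For these $\max_\pm a_Q^\pm\ge4\ell_Q^{n-1}$, so $\sum'\min_\pm a_Q^\pm\le CD'$. Each selected cube is a maximal selected proper subcube of at most one other. Therefore \eqref{eq:neutral} gives
\[
{\sum}'|a_Q^+-a_Q^-|\le4{\sum}'\ell_Q^{n-1}\le\frac12{\sum}'(a_Q^++a_Q^-).
\]
It follows that $\sum'(a_Q^++a_Q^-)\le CD'$. The term $Q_0$ in \eqref{eq:sumQ} gives $\min_\pm a_{Q_0}^\pm\le C\sqrt{D'}$. Altogether,
\[
\min_\pm\int_{B_1}g^\pm\le C\big(D'+\sqrt{D'}\big).
\]
Let $s\to0$ and average over $e$. For any ball $B'$, the average of $2\min_\pm(\partial_eh)^\pm(B')=|\partial_eh|(B')-|\partial_eh(B')|$ is a dimensional multiple of the excess in $B'$. Jensen's inequality concludes the proof.
\end{proof}

\begin{cor}\label{cor:long}
In the setting of Theorem \ref{teo:excess}, let $\tau\in B_{1/4}\setminus\{0\}$, $e=\tau/|\tau|$, and
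\[
\Pi(\tau)=\prod_\pm\int_{B_{1/2}}\big(h(\cdot+\tau,t_0)-h(\cdot,t_0)\big)^\pm,\qquad V_e=\int_J|\partial_eu|\,dt,\qquad \bar m_e=m_e(J)(B_{4n}).
\]
Then, for every $N\ge1$,
\[
\big(\Pi(\tau)-C\bar m_e\big)\int_{B_{3n}\setminus B_{2n}}\min\{V_e,N\}\le C|\D h(t_1)|(B_{4n})+CN\bar m_e .
\]
\end{cor}

\begin{proof}
On each line $L$ parallel to $e$, define $p^\pm=g^\pm(t_0)\mathbf 1_{B_1}/\max\{1,\int_{L\cap B_1}g^\pm(t_0)\}$. These functions have mass at most $C\rho^{n-1}$ on balls of radius $\rho$, so $\KK p^\pm\le C\dist(\cdot,\partial B)$. On $L\cap B_{1/2}$ we have $(h_s(\cdot+\tau)-h_s)^\pm\le2\int_Lp^\pm$. Hence $\liminf_{s\to0}\langle p^+,p^-\rangle\ge c\,\Pi(\tau)$. Apply Lemma \ref{lem:int}(b), integrate in $\varrho$ and let $s\to0$.
\end{proof}

Bounded dissipation also makes all the clocks comparable.

\begin{cor}\label{cor:doubling}
Let $u$ be a weak solution in $B_R\times[t_-,t_+]$ with $h(t_-)\in BV_\loc$. Assume \eqref{eq:osc} with $\e$ small, and $m([t_-,t_+])(B_R)+\EE(t_+,B_R)\le\Lambda$. Then $\sup_t|\D h(t)|(B_{80n})\le C_\Lambda$. For every interval $J$ and every $B_\rho(z)\subset B_{20}$,
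\begin{equation}\label{eq:doubling}
\TT(J,B_{20})+\GG(J,B_{20})\le C_{\Lambda,\rho}\big(1+\TT(J,B_\rho(z))\big).
\end{equation}
Moreover, $\GG(J,B_{20})\le C\e$ if $|J|\le1$.
\end{cor}

\begin{proof}
We have $\osc h(t)\le2$, so $|\D h(t)(B_{80n})|\le C$. The first claim then follows from Theorem \ref{teo:excess}, rescaled. The last claim is the Caccioppoli inequality. It is applied to $u^\pm$ if $u$ has a zero in $B_R\times J$, and to the caloric function $u$ minus a constant otherwise.

The Caccioppoli inequality on unit time intervals and \eqref{eq:sup} give $\GG(J,B_{\rho/4}(z))\le C_\rho(1+\TT(J,B_\rho(z)))$. By \eqref{eq:m}, $|\Delta G_J|(B_{80n})\le C_\Lambda$. Since $G_J\ge0$, in $B_{70n}$ it is a nonnegative harmonic function plus a Green potential bounded in $L^1$. Harnack's inequality now bounds $\GG(J,B_{20})$, and Poincar\'e's inequality bounds $\TT(J,B_{20})$.
\end{proof}

\section{Regularity of flat free boundaries}\label{sec:flat}

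Here we establish the following statement. Its only non-degeneracy assumption is that the clock runs.

\begin{pro}\label{pro:flat}
For every $L$ there is $\eta>0$ such that the following holds. Let $u$ be a weak solution in $B_8\times[t_1-20,t_2]$, $t_1<0<t_2$, with
\[
|u|\le\eta,\qquad\TT([t_1,t_2],B_8)\le L,\qquad\TT([t_1,0],B_1)\ge1 .
\]
Assume that every zero in $B_2\times[t_1,t_2]$ is $\eta$-flat at scale $4$. Then every zero in a neighborhood of $B_1\times\{0\}$ is $\rho^\alpha/10$-flat at all dyadic scales $\rho\le1$, where $\alpha=\alpha(n,c_\pm)>0$. Moreover, every zero in $B_1\times\{0\}$ is regular.
\end{pro}

\subsection{The temperature near a flat point}

\begin{lem}\label{lem:temp}
There are $\alpha\in(0,1/8)$, $\rho_0>0$ and $k_0$ with the following property. Let $|u|\le1$ in $Q_1$ and let $r$ be small and dyadic. Assume that the origin is a zero which is $\rho^\alpha/10$-flat at all dyadic scales $\rho\in[r,1]$, with normal $e_n$ at scale $r$. Set
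\[
\bar r=r^{1-2\alpha},\qquad a^\pm=|u(\pm re_n,0)|/r,\qquad A=\bar r^{-1}\sup_{Q_{\bar r}}|u| .
\]
Then $a^\pm\le CA$, and:
\begin{itemize}
\item[(a)] $\pm u>0$ in $Q_\rho\cap\{\pm x_n>C\rho^{1+\alpha}\}$ and $|u|\le C\rho^{8\alpha}$ in $Q_\rho$, for $r\le\rho\le1$;
\item[(b)] $|u^\pm-a^\pm x_n^\pm|\le CAr^{1+\alpha}(\rho/r)^{3/2}$ in $Q_\rho$, for $r\le\rho\le\bar r$;
\item[(c)] $|u(\pm\rho e_n,-2\rho^2)|\le C\rho a^\pm$, for $\bar r\le\rho\le\rho_0$;
\item[(d)] $\bar r^{-1}\sup_{Q_{3\bar r}(0,-k_0\bar r^2)}|u|\le C(a^++a^-)+r^2\sup_{Q_1}|u|$.
\end{itemize}
\end{lem}

\begin{proof}
Each of the subcaloric functions $u^\pm$ vanishes on a fixed fraction of each $Q_\rho$. So $|u|\le C\rho^\gamma$ in $Q_\rho$, for some $\gamma\in(0,1)$ independent of $\alpha$. We take $\alpha=\gamma/8$. The normals at the scales $\rho$ and $\rho/2$ differ by at most $C\rho^\alpha$, and (a) follows. From now on we treat $u^+$, and we write $\delta_\rho=C\rho^{1+\alpha}$ for the bound on $|x_n|$ that (a) gives in $Q_{4\rho}$.

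\smallskip

\emph{Step 1. Linear bounds.} Suppose that $u^+\ge q(x_n-\delta_\rho)^+$ in $Q_\rho$. In $Q_\rho\cap\{x_n>\delta_{\rho/2}\}$, the caloric function $u-q(x_n-\delta_{\rho/2})$ is at least $-q\delta_\rho$, and it is nonnegative on the flat side. Hence
\[
u^+\ge q(1-C\rho^\alpha)(x_n-\delta_{\rho/2})^+\quad\text{in }Q_{\rho/2}.
\]
By Hopf's lemma in a half-space, we can start this iteration at any $\rho\le\rho_0$ with $q=c\,u(\rho e_n,-2\rho^2)/\rho$. This proves (c). In the same way, $u^+\le q(x_n+\delta_\rho)^+$ in $Q_\rho$ implies the corresponding bound in $Q_{\rho/2}$ with $q(1+C\rho^\alpha)$. So $u^+\le CA\rho$ in $Q_\rho$ for $r\le\rho\le\bar r$.

\smallskip

\emph{Step 2. Expansion.} Let $E(\rho)=\min_a\sup_{Q_\rho}|u^+-ax_n^+|$. The minimizer satisfies $|a|\le CA$, and $|u^+-ax_n^+|\le CA\delta_\rho$ in $Q_\rho\cap\{x_n\le\delta_\rho\}$. In $Q_\rho\cap\{x_n>\delta_\rho\}$, the function $u-ax_n$ is therefore within $CA\delta_\rho$ of a caloric function that is bounded by $E(\rho)$ and vanishes on the flat side. Expanding the latter, we get for a small fixed $\theta$
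\[
E(\theta\rho)\le C\theta^2E(\rho)+CA\rho^{1+\alpha}\le\theta^{3/2}E(\rho)+CA\rho^{1+\alpha}.
\]
Thus $E(\rho)\le CA(\rho^{3/2}\bar r^{-1/2}+\rho^{1+\alpha})\le CAr^{1+\alpha}(\rho/r)^{3/2}$. Comparing the minimizers at consecutive scales gives (b).

\smallskip

\emph{Step 3. Carleson estimate.} Fix an integer $k>1+8/\alpha$ and let $k_0=16^{k+1}$. Let $N_i$ be the supremum of $u^+$ on $\{|x|\le4^i\bar r,\ |t+k_0\bar r^2|\le16^i\bar r^2\}$, for $1\le i\le k$. By (a), the zeros in these cylinders satisfy $|x_n|\le\delta\bar r$ with $\delta=Cr^{\alpha/2}$. Since $u^+$ is subcaloric, $u^+\le C\delta N_{i+1}$ for $x_n\le\delta\bar r$ in a cylinder intermediate between the $i$-th one and the next.

In the part $\{x_n>\delta\bar r\}$ of that cylinder, $u$ is then the sum of two nonnegative caloric functions. One is bounded by $C\delta N_{i+1}$, and the other vanishes on the flat side. The Carleson estimate for the second one, the Harnack inequality and (c) give $N_i\le C\bar ra^++C\delta N_{i+1}$. Iterating, we obtain (d).
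\end{proof}

\subsection{Improvement of flatness}

\begin{proof}[Proof of Proposition \ref{pro:flat}, first part]
\emph{Step 1. Contradiction argument.} Let
\[
\lambda(t)=\Big(\int_{B_1}|u(t-1)|-\beta_0\sup_{B_1}|u(t-1)|\Big)^+ .
\]
By \eqref{eq:sup}, $\int_{t_1}^0\lambda\ge1/2$ if $\beta_0=\beta_0(L)$ and $\eta$ are small. Given any hyperplane, there is a point of $B_1$ at distance at least $c\beta_0$ from it where $|u(\cdot,t-1)|\ge c\lambda(t)$. Suppose that Lemma \ref{lem:temp} applies at a zero in $B_2\times\{t\}$. Flatness at scale $4$, the Harnack inequality and Lemma \ref{lem:temp}(c) with $\rho=\rho_0$ then give
\begin{equation}\label{eq:lambda}
a^++a^-\ge c_L\lambda(t).
\end{equation}

Choose $\theta_r$ with $\int_{t_1}^{\theta_r}\lambda=(1-\sqrt r)/4$, so that $\sup_r\theta_r<0$. Set $\mathcal U_r=B_{1+\sqrt r}\times[\theta_r,t_2]$. We claim that, for each dyadic $r\le1$, all zeros in $\mathcal U_r$ are $r^\alpha/10$-flat at scale $r$.

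Suppose that this fails for a sequence of solutions with $\eta\to0$, and let $r/2$ be the largest scale at which it fails. Then $r\to0$. We rescale by $r$ around a zero in $\mathcal U_{r/2}$ where it fails, and rotate so that its normal at scale $r$ is $e_n$. Set
\[
\e=r^\alpha,\qquad\ell=\e^{-2},\qquad A(t)=\ell^{-1}\sup_{Q_{2\ell}(0,t)}|u| .
\]
Let $t_*<0$ be the rescaled time corresponding to $\theta_r$. Lemma \ref{lem:temp} applies at all zeros in $B_\ell\times[t_*,0]$. At times $t$ when such a zero exists, part (a) gives $|u|\le C\e^6$ in $Q_{2\ell}(0,t)$, hence $A(t)\le C\e^8$. We will reach a contradiction by showing that the origin is $o(\e)$-flat at scale $1/2$.

\smallskip

\emph{Step 2. Following the front.} Let $b$ be a $C^1$ solution, for $t\le0$, of
\[
b'=a^--a^+,\qquad b(0)=0,\qquad\text{where now}\quad a^\pm(t):=\pm u\big((b(t)\pm1)e_n,t\big).
\]
Set $a=a^++a^-$, $s(t)=-\int_t^0a$, and
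\[
U_t(x)=a^+(t)(x_n-b(t))^+-a^-(t)(x_n-b(t))^-,\qquad H=\mathbf 1_{\{x_n>b(t)\}},
\]
so that $\partial_tH=\Delta U_t$. Let $\omega(t)$ be the least number such that $\pm u(\cdot,t)>0$ in $B_4(b(t)e_n)\cap\{\pm(x_n-b(t))>\omega(t)\}$.

Fix $N\ge1$. Consider an interval $I=[t',0]\subset[t_*,0]$ on which $\omega\le\sqrt\e$ and $s\ge-N$. For $t\in I$ there is a zero within distance $\omega(t)$ of $b(t)e_n$, and its normal is within $C(\e+\omega(t))$ of $e_n$. By Lemma \ref{lem:temp}(b), $0<a^\pm\le CA$ and
\begin{equation}\label{eq:exp}
|u^\pm-U_t^\pm|\le C(\e+\omega(t))A(t)\rho^{3/2}\quad\text{in }Q_\rho(b(t)e_n,t),\qquad1\le\rho\le\ell/2 .
\end{equation}
The slopes of Lemma \ref{lem:temp} at that zero differ from $a^\pm(t)$ by at most $C\sqrt\e A(t)$. We integrate Lemma \ref{lem:temp}(d) in time and absorb this error. The shift by $k_0\ell^2$ costs at most $C\e^4$, and by \eqref{eq:sup} the last term in (d) contributes at most $C_Lr$. So, uniformly over intervals $I'\subset I$,
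\begin{equation}\label{eq:clock}
\int_{I'}A\le C\int_{I'}a+o(1).
\end{equation}

Let $\varphi(x',y)$ be a test function which is even in $y$ and independent of $y$ near $y=0$. We evaluate it at $y=x_n-b(t)$. Since $H-h=O(\e^6)$ on the support of $\partial_y\varphi$,
\begin{equation}\label{eq:weak}
\frac d{dt}\int(H-h)\varphi=\int(U_t-u)\Delta\varphi+O(\e^6a).
\end{equation}
In $B_4(b(t)e_n)$ the zeros lie within $C\e$ of the graph of an affine function. Hence $\omega\le C\e+C\max_\varphi|\int(H-h)\varphi|$, where $\varphi$ ranges over a fixed bump function and its products with $x_1,\dots,x_{n-1}$. Together with $\omega(0)\le C\e$, \eqref{eq:exp} and \eqref{eq:weak}, this gives
\[
\omega(t)\le C\e+C\int_t^0(\e+\omega)A .
\]
By Gronwall's lemma and \eqref{eq:clock}, $\omega\le C_N\e$ on $I$.

By Lemma \ref{lem:temp}(a), $\omega\le C(\e+\omega(t'))<\sqrt\e$ on $[t'-1,t']$. So $I$ can be extended until $s=-N$ or $t'=t_*$. The second case does not occur, since \eqref{eq:lambda} and the choice of $\theta_r$ would give $\int_IA\ge c_Lr^{-1/2}$, contradicting \eqref{eq:clock}. Thus, for each $N$, all the above holds with $\omega\le C_N\e$ on an interval which $s$ maps homeomorphically onto $[-N,0]$.

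\smallskip

\emph{Step 3. Convergence to a graph.} Along a subsequence, the sets
\[
\big\{\big(x',(x_n-b(t))/\e,s(t)\big):u(x,t)=0,\ |x_n-b(t)|\le1\big\}
\]
converge locally to a closed set. Over each point of $\R^{n-1}\times(-\infty,0]$ this set has a lowest height $\underline f$ and a highest height $\overline f$. These functions are locally bounded, and lower and upper semicontinuous respectively. We show that $\underline f=\overline f$.

Fix $P=(x_0',s_0)$ and $D_1<\underline f(P)\le\overline f(P)<D_2$. Let $D=D_2-D_1$ and $U_{t,i}=U_t(\cdot-\e D_ie_n)$. For $(x',s(t))$ near $P$, the zeros lie between the heights $b+\e D_1$ and $b+\e D_2$, with a margin of order $\e$. Over a unit time interval, $b$ and $s$ change by $o(\e)$.

The function $u-U_{t,2}$ is caloric above the plane $\{x_n=b(t)+\e D_2\}$, and $-u^--U_{t,2}$ is supercaloric below it. Both are nonnegative on this plane and, by \eqref{eq:exp}, bounded below by a multiple of $-\e A(t)$. The symmetric statements hold for $D_1$. Half-space barriers then give, for $s(t)$ near $s_0$,
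\begin{equation}\label{eq:trap}
U_{t,2}-C_*\e A(t)\big(|x_n-b(t)|+\e\big)\le u\le U_{t,1}+C_*\e A(t)\big(|x_n-b(t)|+\e\big)\quad\text{in }Q_{\rho_*}\big((x_0',b(t)),t\big).
\end{equation}
Here $C_*\ge1$ and $\rho_*>0$ depend on $P,D_1,D_2$, but not on $\e$.

Let $\rho\ll\rho_*$ and $Z^\pm_t=Q_{\rho/2}((x_0',b(t)\pm\rho),t-2\rho^2)$. Define
\[
\gamma^\pm(t)=\frac1\e\fint_{Z_t^\pm}(u-U_{t,2}),\qquad\gamma=\gamma^++\gamma^-,\qquad\tilde\gamma(t)=\frac1\e\sum_\pm\fint_{Z_t^\pm}(U_{t,1}-u).
\]
Then $\gamma+\tilde\gamma=Da$ and, by \eqref{eq:trap}, $\gamma,\tilde\gamma\ge-4C_*\rho A$. With universal constants $c_0\le1\le C_0$ determined below, set
\[
\beta=\frac{c_0D}{12C_0},\qquad\theta=\frac1{20C_0},\qquad E(t)=\beta a(t)+C_*\rho A(t).
\]
Let $s(t')=s_0-\theta\rho$. By symmetry, we may assume that the integral of $\gamma$ over $\{s_0-\theta\rho\le s(t)\le s_0\}$ is at least $D\theta\rho/2$. Let $t''$ be any sequence of times with $s(t'')\to s_0$. For $t\le t''$ define
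\[
q(t)=\frac1\rho\int_{\min\{t,t'\}}^t(c_0\gamma-3C_0E),\qquad\psi(x',t)=b(t)+\e\Big(D_2+\beta\frac{|x'-x_0'|^2}{\rho^2}-q(t)\Big),\qquad d=x_n-\psi .
\]
By \eqref{eq:clock}, if first $\rho$ and then $\e$ is small,
\[
|q|\le\tfrac34\beta+CC_*\rho\le\beta,\qquad q(t'')\ge\tfrac14c_0\theta D-CC_*\rho\ge\tfrac15c_0\theta D .
\]

We claim that the zeros with $|x'-x_0'|\le5\rho$ stay strictly below $\psi$ on $[t',t'']$. Otherwise there is a first contact, at a time $t>t'$, and it has $|x'-x_0'|\le\rho$ because $q\le\beta$. Freeze $a^\pm,\gamma^\pm,A,E$ at this time. In $Q_{4\rho}((x_0',b(t)),t)$ consider
\[
z_+=u-a^+d\quad\text{on }\{d\ge0\},\qquad z_-=-u^--a^-d\quad\text{on }\{d\le0\}.
\]
Both are nonnegative on $\{d=0\}$. By \eqref{eq:trap} and $\partial_t\psi=o(\e)$,
\[
z_\pm\ge-C\e E,\qquad(c_\pm\partial_t-\Delta)z_\pm\ge-C\e E/\rho^2,\qquad\fint_{Z_t^\pm}z_\pm\ge\e(\gamma^\pm-CE).
\]
Add to $z_\pm$ the solution with source $C\e E/\rho^2$, zero data on $\{d=0\}$ and data $C\e E$ on the rest of the parabolic boundary. This solution is at most $C\e E|d|/\rho$ near the contact point, and the sum is a nonnegative supersolution. The weak Harnack and Hopf inequalities give, near the contact point,
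\[
z_\pm\ge\e(c_0\gamma^\pm-C_0E)\,|d|/\rho .
\]
This fixes $c_0$ and $C_0$. Lemma \ref{lem:touch} now applies with $p_\pm=a^\pm\pm\e(c_0\gamma^\pm-C_0E)/\rho$. Since $|\D d|^2=1+O(\e^2)$, it gives
\[
a^--a^+-\e q'\le a^--a^+-\e(c_0\gamma-2C_0E)/\rho+O(\e^2A).
\]
That is, $C_0E/\rho\le O(\e A)$, which is impossible because $E/\rho\ge A>0$.

The claim yields $\overline f(P)\le D_2-c_0\theta D/5$. In the symmetric case, $\underline f(P)\ge D_1+c_0\theta D/5$. Letting $D_1\uparrow\underline f(P)$ and $D_2\downarrow\overline f(P)$, we obtain $\underline f=\overline f=:f$. So $f$ is continuous, and the convergence is locally uniform up to $s=0$.

\smallskip

\emph{Step 4. The limit equation.} For $y>0$ let $w_\e(x',y,t)=\e^{-1}\sum_\pm(U_t-u)(x',b(t)\pm y,t)$. By \eqref{eq:exp} and \eqref{eq:clock}, along a subsequence the push-forward of $w_\e\,dt$ under $s$ converges weakly to $w\,ds$, where $|w|\le C_N(1+|x'|+y)^{3/2}$ for $s\ge-N$. Divide \eqref{eq:weak} by $\e$ and test it with functions of $s(t)$. In the limit,
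\[
\frac d{ds}\int f(x',s)\varphi(x',0)\,dx'=\int_{\{y>0\}}w\,\Delta\varphi .
\]
By \eqref{eq:trap}, $D_1-CC_*y\le w\le D_2+CC_*y$ near $P$. Therefore, for a.e.\ $s$, the function $w(\cdot,s)$ is harmonic with continuous boundary values $f(\cdot,s)$. Moreover, $\partial_sf=\partial_yw|_{y=0}$ in distributions.

\smallskip

\emph{Step 5. Liouville theorem.} Lemma \ref{lem:temp}(a) holds at every zero. Hence, for each $\tau\in\R^{n-1}$, the function $f_\tau=f(\cdot+\tau)+f(\cdot-\tau)-2f$ is bounded on $\R^{n-1}\times(-\infty,0]$. The corresponding second difference of $w$ grows subquadratically, so it is the Poisson integral of $f_\tau$ plus a multiple of $y$.

Consequently, each $\tilde f=f_\tau(\cdot+\tau')-f_\tau$ is a bounded continuous ancient solution of $\partial_s\tilde f+(-\Delta_{x'})^{1/2}\tilde f=0$. Thus $\tilde f(\cdot,0)$ is the Poisson integral of $\tilde f(\cdot,-N)$ at height $N$, for every $N$, and so it is constant. Since $f_\tau$ is bounded, $f_\tau(\cdot,0)$ is constant. Since $f(\cdot,0)$ grows subquadratically, this constant is zero, and $f(\cdot,0)$ is affine. Finally $f(0,0)=0$, and in $Q_1$ we have $s=o(1)$ and $b=o(\e)$. So the origin is $o(\e)$-flat at scale $1/2$, which is the desired contradiction.
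\end{proof}

\subsection{$C^\infty$ regularity}
The remaining step is a version of Koch's theorem \cite{Koc98}. We give a short proof suited to the regularity at hand. Let $P_j$, $j\ge0$, be the Littlewood--Paley projections on $\R^n$. Bony's paralinearization theorem and the standard commutator estimate (\cite{Bon81}, \cite[Chapter 2]{BahCheDan11}) give
\begin{equation}\label{eq:bony}
\|P_j\Phi(W)-D\Phi(W)P_jW\|_{L^2}\le C2^{-j(s+\beta)}\|W\|_{H^s}.
\end{equation}
Here $\Phi$ is smooth with $\Phi(0)=0$, $s>0$, $\beta\in(0,1)$, $W\in H^s\cap C^{0,\beta}$ is vector valued, and $C$ depends on $\Phi,s,\beta$ and $\|W\|_{C^{0,\beta}}$.

\begin{proof}[Proof of Proposition \ref{pro:flat}, second part]
By the first part, near a zero in $B_1\times\{0\}$ the phases are separated by a graph $x_n=f(x',t)$ of parabolic class $C^{1,\alpha}$. By the Schauder and Hopf estimates, on each side $\D u$ is H\"older continuous up to the graph, with exponent $\beta=\alpha/2$ in $(x,t)$, and $\partial_nu>0$. Hence $\mu^\pm=|\D u^\pm|\HH^{n-1}|_{\Gamma_t}dt$, and \eqref{eq:mu} shows that $f\in C^1$ satisfies the Stefan condition.

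Define $X$ by $u(x',X(x',\xi,t),t)=\xi$, and let $\D$ and $\div$ now act on $(x',\xi)$. The heat equations and the Stefan condition combine into
\begin{equation}\label{eq:hodo}
\sigma\,\partial_tX=\div\mathcal A(\D X),\qquad\sigma=\delta_{\{\xi=0\}}+c_+\mathbf 1_{\{\xi>0\}}+c_-\mathbf 1_{\{\xi<0\}},\qquad\mathcal A(p)=\Big(p',-\frac{1+|p'|^2}{p_n}\Big).
\end{equation}
The field $\mathcal A$ is uniformly elliptic on the range of $\D X$, because $D\mathcal A(p)z\cdot z=|z'-p'z_n/p_n|^2+z_n^2/p_n^2$. We modify $\mathcal A$ away from this range so that it is smooth and vanishes at $0$.

Sobolev spaces and the $P_j$ will refer to the variables $y=(x',t)$. Suppose that $X,\D X\in L^2(d\xi;H^s)$ locally. This is true for $0<s<\beta$. We show that $s$ can be increased by $\beta/2$.

First, $X\in L^2(\sigma;H^{s+1/2})$ locally. Indeed, for a cut-off function $\zeta$, the product $Y=\zeta X$ solves $\sigma\partial_tY=\div F_1+\sigma F_0$ with $F_1\in L^2(d\xi;H^s)$ and $F_0\in L^2(\sigma;H^s)$. Take the Fourier transform in $y$, with dual variables $(k,\tau)$, and test in $\xi$ with the conjugate of $\widehat Y$. Together with the trace inequality, this gives
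\[
(1+|k|+|\tau|)\|\widehat Y\|^2_{L^2(\sigma)}\le C\big(\|\widehat{\D Y}\|^2_{L^2}+\|\widehat F_1\|^2_{L^2}+\|\widehat F_0\|^2_{L^2(\sigma)}\big),
\]
which proves the assertion.

Next, let $\zeta=\zeta(y)$ and $Y_j=P_j(\zeta X)$. We apply \eqref{eq:bony} for each $\xi$ and use the decay of the kernel of $P_j$. On compact subsets of the interior of $\{\zeta=1\}$ we get
\[
\sigma\,\partial_tY_j=\div\big(D\mathcal A(\D X)\D Y_j+\mathcal R_j\big)+O(2^{-j(s+1)})\,\sigma,\qquad\|\mathcal R_j\|_{L^2}\le C2^{-j(s+\beta)} .
\]
Since $\|Y_j\|_{L^2(\sigma)}\le C2^{-j(s+1/2)}$, the Caccioppoli inequality gives $\|\D Y_j\|_{L^2}\le C2^{-j(s+\beta)}$ locally. Hence $\D X\in L^2(d\xi;H^{s+\beta/2})$ locally.

By iteration, $f=X|_{\xi=0}$ belongs to every $H^s_\loc$, so $f\in C^\infty$.
\end{proof}

\section{The $\e$-regularity theorem}\label{sec:eps}

We now combine the results of the last two sections.

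\begin{proof}[Proof of Theorem \ref{teo:eps}]
Consider a sequence of solutions with $\e\to0$, each having a zero in $B_1\times\{0\}$. It suffices to prove the conclusion along a subsequence. We omit the index.

By \eqref{eq:osc}, $u\to0$ uniformly on any intervals $J\ni0$ for which $\TT(J,B_1)$ stays bounded. Indeed, if $|u|$ reached a fixed positive value, it would stay above half of that value for a time of order $1/\e$. Such intervals can be extended to the left by any bounded amount within $[t_-,t_+]$. Define $t_1<0$ by $\TT([t_1,0],B_1)=1$, and let $t_2=\min\{1,t_+\}$. By \eqref{eq:doubling}, $\TT([t_1,t_2],B_{20})\le L=L(\Lambda)$.

\smallskip

\emph{Step 1. Half-spaces in measure.} We claim that, for any times $t\in[t_-,t_2]$, a subsequence of $\chi(t)$ converges in $L^1(B_{10})$ to the indicator of a half-space, whose boundary may miss $B_{10}$.

We have $h(t)=\chi(t)+\text{const}+o(1)$. By Corollary \ref{cor:doubling}, a subsequence of $\chi(t)$ converges in $L^1(B_{80n})$ to some $\mathbf 1_E\in BV$. In case (A), Theorem \ref{teo:excess} gives $\EE(t,B_{10})\to0$. So the normal $\nu_E$ is constant in $B_{10}$.

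In case (B), use Corollary \ref{cor:long}, dilated by $20$, on $J=[t,t_+]$. Note that $\GG(J,B_1)\to\infty$. So, outside a set of directions $e$ of measure $o(1)$, we have $\bar m_e\to0$ and $\int_{B_1}V_e\to\infty$. For these directions $|\Delta V_e|(B_{80n})$ is bounded. As in the proof of Corollary \ref{cor:doubling}, it follows that $V_e\to\infty$ in measure in $B_{60n}$. Since $N$ is arbitrary, $\Pi(\tau)\to0$ in measure. Hence, for every small $\tau$, the function $\mathbf 1_E(\cdot+\tau)-\mathbf 1_E$ does not change sign in $B_{10}$. So $\nu_E\cdot e$ does not change sign for any $e$, and again $\nu_E$ is constant.

\smallskip

\emph{Step 2. The phases are pure.} Let $s\in[t_1-16,t_2]$ with $\chi(s)\to\mathbf 1_E$, and let $B_{4\rho}(z)\subset B_9\setminus E$. We claim that eventually $u(\cdot,s)<0$ in $B_\rho(z)$.

Fix $\kappa>0$ so small that a half-space occupying volume at most $\kappa$ in $B_{3\rho}(z)$ misses $B_{2\rho}(z)$. Let $s'<s$ be the latest time at which
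\[
\TT([s',s],B_{\rho/2}(z))=1\qquad\text{or}\qquad\int_{B_{3\rho}(z)}\chi(s')=\kappa .
\]
It exists by \eqref{eq:doubling}, because $\TT([t_-,s],B_1)\to\infty$. Let $J=[s',s]$. Then $\TT(J,B_{20})$ is bounded, $u\to0$ uniformly on $J$, and \eqref{eq:sup} gives
\begin{equation}\label{eq:supJ}
\int_J\sup_{B_9}|u|\,dt\le C_{\Lambda,\rho} .
\end{equation}
By Step 1, $\sup_J\int_{B_{2\rho}(z)}\chi\to0$. So $\int_J\int_{B_{2\rho}(z)}u^+\to0$ by \eqref{eq:supJ}. The claim now follows from Lemma \ref{lem:clear}, unless $\int_J\int_{B_{\rho/2}(z)}u^-\to0$ along a subsequence.

Suppose that this happens. Then $s'$ is given by the second condition. By the equation, $\chi$ changes little in distributions over intervals with small clock $\TT(\cdot,B_{20})$. So, given a small $\sigma>0$, Step 1 lets us split $J$ into a bounded number of intervals $J'$ with the following property. Along a subsequence, there is a slab of width $\sigma$ whose complement in $B_9$ consists of two convex sets $W^-\supset B_{\rho/2}(z)$ and $W^+$, possibly empty, such that $\chi\to0$ in $L^1(W^-)$ and $\chi\to1$ in $L^1(W^+)$, uniformly on $J'$.

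By \eqref{eq:supJ}, $\int_{J'}u^\mp\to0$ in $L^1(W^\pm)$. The Laplacian of $\int_{J'}u$ is the increment of $h$ over $J'$, which tends to zero in $W^-$. So the weak limit of $\int_{J'}u^-$ is harmonic in $W^-$. It vanishes on $B_{\rho/2}(z)$, hence in all of $W^-$. By \eqref{eq:supJ}, the slabs contribute $O(\sigma)$ in total. As $\sigma$ is arbitrary, $\int_J\int_{B_9}u^-\to0$.

Therefore $\mu^-(B_{3\rho}(z)\times J)\to0$. By \eqref{eq:mu}, $\int_{B_{3\rho}(z)}\chi(s)\ge\kappa-o(1)$, a contradiction.

\smallskip

\emph{Step 3. Conclusion.} The same argument applies to the other phase. By the equation, the limit $E$ does not change if $s$ is moved by a bounded amount. So all zeros in $B_2\times[t_1,t_2]$ are $o(1)$-flat at scale $4$, and Proposition \ref{pro:flat} applies. For each fixed $\rho$, the normal at a zero in $B_1\times\{0\}$ differs from its normal at scale $4$ by at most $C\rho^\alpha+o(1)$. The normals at scale $4$ of any two such zeros differ by $o(1)$. This completes the proof.
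\end{proof}

\section{The singular set}\label{sec:sing}

In this last section we prove Theorem \ref{teo1}, whose assumptions are now in force. By Lemma \ref{lem:mush}, $\chi\in\{0,1\}$. By uniform continuity, \eqref{eq:osc} holds for all rescalings at small scales, locally uniformly in the center. We set
\[
M:=m([0,T])+|\D h(T)|,\qquad\mathbf M:=\mathbf m([0,T])+F(\D h(T)).
\]
By Section \ref{sec:diss}, $M$ is a Radon measure on $\Omega$, and $\mathbf M=\mathbf AM$ for a bounded matrix field $\mathbf A$ with trace $1$.

\subsection{Size}

\begin{pro}\label{pro:size}
There is $c=c(n,c_\pm)>0$ such that, for every compact $K\subset\Omega\setminus\Gamma_0$ and some $r_K>0$,
\begin{equation}\label{eq:dens}
M(B_r(x))\ge c\,r^{n-1}\qquad\text{for all }x\in S\cap K,\ r<r_K .
\end{equation}
Consequently $\HH^{n-1}|_{S\setminus\Gamma_0}\le CM$, and the $r$-neighborhood of $S\cap K$ has volume $O(r)$.
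\end{pro}

\begin{proof}
Near $K$, the function $|u|$ is bounded below on some initial time interval. Rescale by a small $r$ around a singular point $(x,t)$ with $x$ near $K$. The clock $\TT$ between $0$ and $t$ is then of order $r^{-2}$. We use Theorem \ref{teo:eps}(A) on the whole interval $[0,T]$, with $\Lambda=\delta=1$. Since the point is singular, $M(B_{Rr}(x))\ge\e r^{n-1}$. This passes to the closure, and the consequences follow by a covering argument.
\end{proof}

\subsection{Rectifiability}

\begin{pro}\label{pro:rect}
The set $S$ is countably $\HH^{n-1}$-rectifiable.
\end{pro}

\begin{proof}
Otherwise there is a compact, purely unrectifiable set $S'\subset S\setminus\Gamma_0$ with $0<\HH^{n-1}(S')<\infty$. Then $\HH^{n-1}$-a.e.\ $x\in S'$ is a Lebesgue point of $\mathbf A$ with respect to $M$, and satisfies
\begin{equation}\label{eq:generic}
M(B_r(x))=O(r^{n-1}),\qquad M(B_r(x)\setminus S')+|\D h(0)|(B_r(x))=o(r^{n-1}).
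\end{equation}
For the last term we used that $h(0)$ is a continuous $BV$ function near $S'$. Let $\nu_x$ be the first non-zero row of $\mathbf A(x)$, normalized.

\smallskip

\emph{Step 1. The blow-ups of $\mathbf M$ are curl free.} Rescale around such a point $x$ by a sequence $r\to0$. By \eqref{eq:generic}, Theorem \ref{teo:excess} and Lemma \ref{lem:bulk}(a),
\[
M(B_R)+\sup_t|\D h(t)|(B_R)\le\Lambda\quad\text{for some }\Lambda,\qquad\int_{B_1}\mathfrak e\to0 .
\]
Split the time interval into consecutive \emph{blocks} with $\GG(\cdot,B_1)=1$, except for the last one, where $\GG(\cdot,B_1)\le1$. By Corollary \ref{cor:doubling}, the length of the full blocks tends to infinity. So each of them contains a \emph{marked} time at which $u\in H^1(B_1)$ and $\int_{B_1}|\D u|=o(1)$.

Given $\delta\in(0,1]$, call a block \emph{$\delta$-good} if it is preceded and followed by $L_\delta$ full blocks, and these $2L_\delta+1$ blocks have total dissipation at most $1/L_\delta$ in $B_R$. By \eqref{eq:doubling}, we can fix $L_\delta$ so large that Theorem \ref{teo:eps}(B) applies at every time of a $\delta$-good block. Since $M(B_R)\le\Lambda$, at most $N_\delta$ blocks are not $\delta$-good, with $N_\delta$ independent of $r$.

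We can therefore cover the blocks that are not $1$-good by at most $N_1$ disjoint intervals $J_i$ with two properties. First, $\GG(J_i,B_1)\le C_\delta$. Second, each endpoint of $J_i$ is the initial time, the final time, or the marked time of a $\delta$-good block. The first $J_i$ starts at the initial time, and the last one ends at the final time. We estimate the contributions to $\mathbf M$ in $B_1$.
\begin{itemize}
\item On an interval $J$ between two of the $J_i$ there are no singular points over $B_1$. By Lemma \ref{lem:bulk}(b) and \eqref{eq:generic}, $|\mathbf m(J)|(B_1)=o(1)$.
\item On $J_i$ we use \eqref{eq:bm}. By Lemma \ref{lem:bulk}(a), the curl of $\Delta\int_{J_i}F(\D u)$ tends to zero in distributions.
\item At the marked time of a $\delta$-good block, Theorem \ref{teo:eps} shows that $F(\D h)$ differs from $\nu_0\otimes\D h$ by a measure of mass $C\Lambda\delta+o(1)$, for a constant vector $\nu_0$. The rows of $\nu_0\otimes\D h$ are curl free.
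\item At the initial time, $F(\D h)$ has mass $o(1)$ by \eqref{eq:generic}. At the final time, it cancels with the last term of $\mathbf M$.
\end{itemize}
Since $N_1$ does not depend on $\delta$, we conclude that $\curl\mathbf M\to0$ in $B_1$.

Any weak limit $M_\infty$ of the rescaled measures thus satisfies $\curl(\nu_xM_\infty)=0$ in $B_1$. This means that it is invariant along $\nu_x^\perp$. By \eqref{eq:dens} its support contains $0$, and hence the disc $\nu_x^\perp\cap B_1$. Using \eqref{eq:generic} once more, we obtain in the original variables
\begin{equation}\label{eq:plane}
\sup\big\{\dist(y,S):y\in(x+\nu_x^\perp)\cap B_r(x)\big\}=o(r).
\end{equation}

\smallskip

\emph{Step 2. Projection argument.} We replace $S'$ by a compact subset of positive measure on which the supremum in \eqref{eq:plane} is at most $r/100$ for all $r<r_0$, and $|\nu_x-\nu_0|\le1/100$ for a fixed $\nu_0$. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat95}, almost every projection of $S'$ onto a hyperplane is negligible. So we can choose coordinates with $|e_n-\nu_0|\le1/100$ and $\HH^{n-1}(\pi(S'))=0$, where $\pi(x)=x'$.

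Take $x_0\in S'$ with $M(B_r(x_0)\setminus S')=o(r^{n-1})$. Let $r$ be small, $r_k=2^{-k}r$, and let $z\in\R^{n-1}\setminus\pi(S')$ with $|z-\pi(x_0)|\le r$. Suppose that $x_k\in S'$ satisfies $|\pi(x_k)-z|\le r_k$. The point of $x_k+\nu_{x_k}^\perp$ above $z$ lies in $B_{2r_k}(x_k)$, so there is $y_k\in S$ within $r_k/50$ of it. If $B_{r_k/4}(y_k)$ meets $S'$, pick $x_{k+1}$ in the intersection. Then $|\pi(x_{k+1})-z|\le r_{k+1}$ and $|x_{k+1}-x_k|\le3r_k$.

Since $z\notin\pi(S')$, the process stops at some $k$. Let $\lambda$ be the push-forward under $\pi$ of the restriction of $M$ to $B_{10r}(x_0)\setminus S'$. By \eqref{eq:dens} at $y_k$, the ball of radius $r_k$ centered at $z$ has $\lambda$-measure at least $c\,r_k^{n-1}$. So the maximal function of $\lambda$ is at least $c$ almost everywhere in a ball of radius $r$. The weak type inequality gives $r^{n-1}\le CM(B_{10r}(x_0)\setminus S')$, a contradiction.
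\end{proof}

\subsection{The number of singular times}
To apply Theorem \ref{teo:eps} on short time intervals, we must know that the clock does not stop.

\begin{lem}\label{lem:wait}
For $\HH^{n-1}$-a.e.\ $x\in S$ and every interval $J\subset[0,T]$ of positive length,
\begin{equation}\label{eq:wait}
\lim_{r\to0}r^{-n-2}\,\TT(J,B_r(x))=\infty .
\end{equation}
\end{lem}

\begin{proof}
It suffices to consider intervals with rational endpoints. By Proposition \ref{pro:rect}, at $\HH^{n-1}$-a.e.\ $x\in S$ there is a hyperplane $\nu^\perp$ with the following property. The rescalings at $x$ of $M$, and of $m([0,t])$ and $|\D h(t)|$ for rational $t$, converge to finite multiples of $\HH^{n-1}|_{\nu^\perp}$. We call these multiples the densities. If $x\in\Gamma_0$, we may also assume that $\Gamma_0$ is differentiable at $x$ with normal $\nu$.

Fix $\eta>0$ so small that the positive harmonic function in the cone $\mathcal C=\{z:(z-x)\cdot\nu>\eta|z-x|\}$ vanishing on $\partial\mathcal C$ has homogeneity less than $3/2$. For $z\in\mathcal C$ let $\rho_z=\eta|z-x|/(2R)$. As $z\to x$, each of the above measures gives mass $o(\rho_z^{n-1})$ to $B_{R\rho_z}(z)$.

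\smallskip

\emph{Step 1. A dichotomy.} Let $\gamma_J(r)$ be the mean of $G_J$ on $\partial B_r(x)$. By \eqref{eq:m}, the derivative $\gamma_J'(r)=\Delta G_J(B_r(x))/|\partial B_r|$ has a finite limit $\theta_J$ as $r\to0$, and $\theta_J$ is additive in $J$. If $\gamma_J(0+)>0$, the rescaled clock $\GG$ tends to infinity, and \eqref{eq:wait} follows from \eqref{eq:doubling}.

Otherwise $\gamma_{J'}(r)/r\to\theta_{J'}\ge0$ for every rational subinterval $J'=[t',t'']$. Since $m\ge0$, we have $|\D h(t)|\le|\D h(t')|+\Delta G_{[t',t]}$. Testing with a cut-off function, we get, as $z\to x$ in $\mathcal C$,
\begin{equation}\label{eq:whit}
\rho_z^{1-n}\sup_{t\in J'}|\D h(t)|(B_{2\rho_z}(z))+\rho_z^{-n-1}\GG(J',B_{2\rho_z}(z))\le C\theta_{J'}+o(1).
\end{equation}
It is enough to find $J'$ and $r_0$ such that $u$ has no zeros in $(\mathcal C\cap B_{r_0}(x))\times J'$. Indeed, $|u|$ is then a positive caloric function there. By the boundary Harnack inequality, $\fint_{B_r(x)}|u(t)|\ge c\,r^{3/2}$ for small $r$ and for $t$ in a subinterval of $J'$, with $c>0$ independent of $r$. This gives \eqref{eq:wait}.

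\smallskip

\emph{Step 2. Initial intervals.} Let $J=[0,t]$. If $x\notin\Gamma_0$, then \eqref{eq:wait} is obvious, so let $x\in\Gamma_0$. By \eqref{eq:m} and the lower semicontinuity of the total variation, $m([0,t''])$ decreases to zero as $t''\to0$. Hence so does its density, at a.e.\ $x$. Since the jumps of $h$ have size $1$, at a.e.\ such $x$ the density of $|\D h(0)|$ is $1$ and that of $|\D h(t'')|$ is at most $1$. Therefore $\theta_{J'}$ is as small as we wish for $J'=[0,t'']$ with $t''$ small.

Say $u(\cdot,0)<0$ on the side of $\mathcal C$, and rescale $B_{2\rho_z}(z)$ to $B_2$. By \eqref{eq:whit}, the isoperimetric inequality and continuity in time, $\int_{B_2}\chi$ stays small on $J'$. Then $\int_{J'}\int_{B_2}u^+$ is small, by Poincar\'e's inequality and \eqref{eq:whit}. The second case of Lemma \ref{lem:clear} gives $u(z,\cdot)<0$ on $J'$, for all $z\in\mathcal C$ near $x$.

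\smallskip

\emph{Step 3. General intervals.} By additivity, we can choose $J'\subset J$ with $0<t'<t''<T$ and $\theta_{J'}$ as small as we wish. Suppose that $u(z,t)=0$ for some $t\in J'$ and some $z\in\mathcal C$ close to $x$. By Step 2 and \eqref{eq:doubling}, $\rho_z^{-n-2}\TT([0,t'],B_{\rho_z}(z))$ is large. Moreover, $\rho_z^{1-n}M(B_{R\rho_z}(z))$ is small. By Theorem \ref{teo:eps}(A), the point $(z,t)$ is $1/10$-flat at scale $\rho_z$. Hence $|\D h(t)|(B_{\rho_z}(z))\ge c\rho_z^{n-1}$, which contradicts \eqref{eq:whit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Part (a) follows from Propositions \ref{pro:size} and \ref{pro:rect} and the assumption on $\Gamma_0$. Part (b) follows from $\HH^{n-1}(\Gamma_t\cap K)\le|\D h(t)|(K)+\HH^{n-1}(S\cap K)$.

For (c), let $t$ be rational. At $\HH^{n-1}$-a.e.\ $x$, either $|\D h(t)|$ has zero $(n-1)$-density, or it has finite upper density and $x$ is a Lebesgue point of the polar vector of $\D h(t)$. In both cases
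\begin{equation}\label{eq:exc0}
\EE(t,B_r(x))=o(r^{n-1}).
\end{equation}
Let $x\in S$ satisfy Lemma \ref{lem:wait}, and \eqref{eq:exc0} for all rational $t$. Suppose that $x$ has at least $N$ singular times. Enclose them in the interiors of disjoint intervals $J_1,\dots,J_N$ with rational endpoints.

For small $r$, all the hypotheses of Theorem \ref{teo:eps}(A), with $\Lambda=\delta=1$, hold on each $J_i$, except possibly the one on the dissipation. That hypothesis must therefore fail: $m(J_i)(B_{Rr}(x))\ge\e r^{n-1}$. Summing over $i$,
\[
\liminf_{r\to0}r^{1-n}M(B_r(x))\ge cN,\qquad c=c(n,c_\pm).
\]
By the density comparison theorem, the integral in \eqref{eq:main} is at most $CM(K)$.

Finally, $\Sigma\subset S\times(0,T)$ and $S$ is rectifiable, so $\HH^n(\Sigma)=0$ by Fubini's theorem. The bound on $\sum_t\HH^{n-1}(\Sigma_t\cap K)$ is contained in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
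Let $\Omega'\Subset\Omega\setminus\Gamma_0$. For some $t_*>0$, $u$ has no zeros in $\Omega'\times[0,2t_*]$, so $h(t_*)$ is smooth in $\Omega'$. Apply Theorem \ref{teo1} and Proposition \ref{pro:size} in $\Omega'\times[t_*,T]$.
\end{proof}

\end{document}
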